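\documentclass[letterpaper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Gnp}{\mathcal{G}(n,p)}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\hD}{\widehat D}
\newcommand{\mF}{\mathcal{F}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\unc}{unc}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\crowd}{cr}

\title{Random graphs of non-constant degree:\\
The choice number up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are absolute constants $\gamma,C>0$ such that, for
$\ln^5n\le np\le n^{\gamma}$, with high probability the choice number of
$\Gnp$ exceeds its chromatic number by at most $C$. In particular, the choice
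number lies within a constant of the solution $k$ of $2k\ln k=np$. Alon,
Krivelevich and Sudakov suggested that the two parameters may typically be
equal, and Wang and Zeng recently proved that their ratio tends to one. Our
proof follows a weighted count of list colorings as the vertices are added one
by one. It combines the pinning lemma with a first moment bound for many
colorings at once, and its estimates are strong enough for lists that are
chosen after the graph.
\end{abstract}

\section{Introduction}
The binomial random graph $\Gnp$ has vertex set $V=[n]$ and contains each pair
as an edge independently with probability $p$. An event holds \emph{with high
probability} (w.h.p.) if its probability tends to one as $n\to\infty$. We write
$e(S)$ for the number of edges spanned by a vertex set $S$, $N(v)$ for the
neighborhood of $v$, and $x_+=\max\{x,0\}$.

The chromatic number of a sparse random graph is known very precisely.
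Bollob\'as \cite{Bol88} and {\L}uczak \cite{Luc91a} found its asymptotic value.
Following Shamir and Spencer \cite{SS} and {\L}uczak \cite{Luc91b}, Alon and
Krivelevich \cite{AK} proved that it is concentrated on two consecutive values
for $p\le n^{-1/2-\eps}$. Ben-Shimon and Krivelevich \cite{BK} proved the same
for random regular graphs of degree $o(n^{1/5})$. These arguments do not say
where the values lie. For $\Gnp$ this was answered by Achlioptas and Naor
\cite{AN} when $np$ is constant, and up to three values by Coja-Oghlan,
Panagiotou and Steger \cite{CPS} when $np\le n^{1/4-\eps}$.

The proofs in \cite{AK,BK} finish by coloring a small set of vertices from
lists. Here we ask what happens when all vertices have lists. The \emph{choice
number} $\ch(G)$ is the least $m$ such that, whenever every vertex is given a
list of $m$ colors, $G$ has a proper coloring from these lists. It is at least
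$\chi(G)$, and it is unbounded already on bipartite graphs \cite{ERT}. Kahn
(see \cite{Alon}) showed that the two parameters are asymptotically equal in
$\mathcal G(n,1/2)$. Alon, Krivelevich and Sudakov \cite{AKS} determined the
order of $\ch(\Gnp)$, conjectured asymptotic equality whenever $np\to\infty$,
and suggested that the two parameters might even coincide w.h.p. For sparse
graphs the best bound was for a long time the estimate
$\ch\le(2+o(1))\chi$ of Krivelevich and Vu \cite{KV}. The conjecture has now
been proved.

\begin{thm}[Wang and Zeng \cite{WZ}]\label{t:WZ}
If $np\to\infty$, then w.h.p. $\ch(\Gnp)=(1+o(1))\chi(\Gnp)$.
\end{thm}

The on-line analogue is treated in \cite{FMPP,Paint}. For sparse graphs
Theorem \ref{t:WZ} bounds the difference $\ch-\chi$ by $o(np/\ln(np))$, and the
true size of the difference is left open in \cite{WZ}. We show that it is
bounded, even when the average degree is a small power of $n$.

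\begin{thm}\label{t:main}
There are absolute constants $\gamma,C>0$ with the following property. Let
$\ln^5n\le np\le n^{\gamma}$, and let $k$ be the real number with $2k\ln k=np$.
Then w.h.p.
\[
k-1<\chi(\Gnp)\le\ch(\Gnp)\le k+C .
\]
\end{thm}

Thus, in this range, the choice number is located up to a bounded number of
explicit values, just as the chromatic number is. The lower bound is the usual
first moment estimate.

The hard lists are those that are almost identical. Suppose that there are
$k+s$ colors and that each vertex misses about $s$ of them. Removing large
independent sets one after another wastes too many colors, so we have to count
colorings. But there are about $\exp(ns\ln(k/s))$ list assignments, far too
many for a union bound over second moment estimates. We instead add the
vertices in a random order and follow the logarithm of a weighted number of
colorings, in the spirit of Johansson, Kahn and Vu \cite{JKV}. Three
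observations drive the proof.
\begin{itemize}
\item After pinning a few vertices, a new vertex sees nearly independent colors
on all but a few exceptional neighbors. Each exceptional neighbor costs a
factor $n^{-\Omega(1)}$ in probability, but changes the number of colorings
only by a relative amount of about $1/k$. This pays for the union bound.
\item A first moment bound for $(\ln k)^{O(1)}$ colorings at once shows that,
as long as colorings are plentiful, most vertices have nearly uniform colors.
\item Vertices with too many exceptional neighbors are put into color classes
fixed in advance, and the process is restarted. Their edges are never examined
again, so failures in different rounds can be charged to disjoint sets of
edges. This forces the rounds to end.
\end{itemize}

Section \ref{s:prelim} contains conventions and tools, and Section
\ref{s:structure} collects properties of $\Gnp$. Section \ref{s:core} treats
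almost identical lists. In Section \ref{s:proof} we reduce arbitrary lists to
this case and prove Theorem \ref{t:main}.

\section{Preliminaries}\label{s:prelim}
\subsection{Conventions and known results}
Throughout the paper
\[
d=np=2k\La,\qquad \La=\ln k,\qquad a=n/k=2\La/p ,
\]
so $a$ is the size of a typical color class. We fix a large constant $\beta$.
We then fix $\delta,\eps,\gamma,1/C_0$ in this order, each sufficiently small
in terms of the earlier constants. Constants in $O(\cdot)$ and $\Omega(\cdot)$
are absolute, while those in $O_*(\cdot)$ may depend on $\beta$ and $\delta$.
Since $d\le n^\gamma$, every factor $k^{O_*(1)}$ below is at most $n^{0.001}$.
We assume that $n$ is large and omit roundings that do not matter.

We use the inequalities of Chernoff, Hoeffding (also for sampling without
replacement) and Azuma, and the following results.

\begin{thm}[\cite{CPS}]\label{t:CPS}
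If $Np\to\infty$ and $p\le N^{-4/5}$, then w.h.p.
$\chi(\mathcal G(N,p))\le y+O(1)$, where $2y\ln y=Np$.
\end{thm}

\begin{thm}[{\cite[Theorem 5]{Bol98}; see also \cite{WZ}}]\label{t:Bol}
Let $u(N)$ be the probability that $\mathcal G(N,p)$ has no independent set of
size $r$. If $2\le r\le N\le N'$, then $u(N')\le u(N)^{N'(N'-1)/(N(N-1))}$.
\end{thm}

\subsection{Stable states}\label{s:states}
Consider a random $\sigma\in[q]^S$, where $q\le2k$ and $S\subseteq V$. The
pinning lemma of Montanari \cite{Mon} and of Raghavendra and Tan \cite{RT}
gives a set $\Pi$ of at most $\lceil\sqrt n\rceil$ vertices such that the
mutual informations of $\sigma(u)$ and $\sigma(v)$ given $\sigma|_\Pi$, summed
over $u,v\in S$, total at most $n^{3/2}\ln q$. (Apply the chain rule to
$\sigma(u)$ and the colors of $\lceil\sqrt n\rceil$ independent random
vertices.) Fix the first such $\Pi$. The conditional distributions given
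$\sigma|_\Pi$ are called \emph{states}, as in \cite{CP}.

A state is \emph{stable} if its probability is at least $\exp(-n^{0.6})$ and
the covariance matrix of the indicators $\mathbf 1[\sigma(u)=c]$ under it has
operator norm at most $n^{0.8}$. By Pinsker's inequality the squared Frobenius
norm of this matrix has mean at most $2n^{3/2}\ln q$. Hence the unstable states
have total probability at most $n^{-0.09}$. In a stable state, Chebyshev's
inequality shows that for any sets $A_u\subseteq[q]$,
\begin{equation}\label{e:conc}
|\{u:\sigma(u)\in A_u\}|\text{ is within $n^{0.95}$ of its mean with
probability at least }1-qn^{-0.1}.
\end{equation}

\begin{lem}\label{l:exc}
Let $\nu$ be a stable state with marginals $\mu_u(c)=\nu(\sigma(u)=c)$, and let
$|S|\ge n^{0.995}$. To every sequence $N$ of at most $2d$ distinct vertices of
$S$ one can assign a set $E\subseteq N$ of \emph{exceptional} vertices such
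that, for all $c$,
\[
\nu(c\notin\sigma(N))\ge\Big(1-\sum_{u\in E}\mu_u(c)\Big)_+
\prod_{u\in N}(1-\mu_u(c))-n^{-0.04},
\]
and such that $\Ex\,n^{|E|/50}\le2$ when $N$ is a uniformly random sequence of
a given length.
\end{lem}
\begin{proof}
Given a family of pairs $(\mathcal A,c)$, each an event and a color, we
\emph{scan} a sequence as follows. Go through it in order. Mark $u$ if, for
some pair in the family, the events $\{\sigma(u)=c\}$ and
$\mathcal A\cap\{\text{no earlier unmarked vertex has color }c\}$ have
covariance exceeding $n^{-0.05}$ in absolute value. By induction, for each
pair,
\begin{equation}\label{e:scan}
\nu(\mathcal A,\text{ no unmarked vertex has color }c)
=\nu(\mathcal A)\prod_{u\text{ unmarked}}(1-\mu_u(c))\pm2dn^{-0.05}.
\end{equation}
The squared covariances of a fixed event with all the indicators sum to at most
$n^{0.8}$. So at any moment each pair would cause at most $n^{0.9}$ vertices of
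$S$ to be marked.

Scan $N$ with the pairs $([q]^S,c)$, and let $E_1$ be the marked set. Then scan
$N\setminus E_1$ with the pairs $(\{\sigma(w)=c\},c)$ for $w\in E_1$ and
$c\in[q]$, and let $E_2$ be the marked set. Put $E=E_1\cup E_2$. By
\eqref{e:scan} and a union bound over $w\in E_1$,
\[
\nu(c\notin\sigma(N))\ge\Big(\prod_{u\in E_2}(1-\mu_u(c))
-\sum_{w\in E_1}\mu_w(c)\Big)\prod_{u\in N\setminus E}(1-\mu_u(c))-n^{-0.04},
\]
which implies the first claim.

For random $N$, each vertex is marked with conditional probability at most
$n^{-0.08}$. For the second scan this is true once we fix a candidate for the
set of positions of $E_1$ and reveal these positions first. A union bound over
positions gives
\[
\Pr[\max\{|E_1|,|E_2|\}\ge m]\le2\big((2d+1)^2n^{-0.08}\big)^m\le n^{-0.07m},
\]
and the second claim follows.
\end{proof}

\section{Some structural properties of $\Gnp$}\label{s:structure}
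\subsection{Edges and independent sets}
Let $\tau_j=\tau_0^{(3/2)^j}$, where the absolute constant $\tau_0>0$ is so
small that $\sum_{j\ge0}\tau_j^{1/200}\le1/8$. Let $\Gamma$ be the set of
graphs on $V$ with the following properties, for suitable implicit constants.
\begin{enumerate}
\item\label{G1} All degrees are $d\pm d^{2/3}$, and $e(V)\le pn^2/2+n^{2/3}$.
Subtracting $p$ from every entry of the adjacency matrix leaves a matrix of
operator norm $O(\sqrt d)$.
\item\label{G2} Every set $X$ spans $O(|X|(p|X|+\La))$ edges. If
$0<|X|\le nk^{-1.05}$, it spans fewer than $30|X|$ edges.
\item\label{G3} Every set of at least $n/\La^{50}$ vertices contains an
independent set of size $\alpha$, where $\alpha=a(1-O(\ln\La/\La))$ is a fixed
integer not exceeding $a$.
\item\label{G4} For every $X$ with $|X|\le1/p$ there is a set $W$, disjoint
from $X$ and with no edges to $X$, such that $|W|\ge n/4$ and
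$\chi(G[W])\le(1+O(1/\La))|W|/a$.
\item\label{G5} For every $T$ with $|T|\le2\beta/p$, at least
$(e^{-p|T|}-1/\La)n$ vertices have no neighbor in $T$.
\item\label{G6} If $\tau_j\ge\La^{-60}$, then no set of at most
$a\tau_j^{-3/2}$ vertices contains $\lceil\tau_j^{-7/4}\rceil$ independent sets
of size at most $a$ that together cover at least $\tau_j^{-1.74}a^2/4$ pairs.
\end{enumerate}

\begin{lem}\label{l:Gamma}
W.h.p. $\Gnp\in\Gamma$.
\end{lem}
\begin{proof}
The norm bound is due to Feige and Ofek \cite{FO}. The rest of Property
\ref{G1}, and Properties \ref{G2} and \ref{G5}, follow from Chernoff's
inequality and union bounds. For the second part of Property \ref{G2}, note
that $\binom nx(xp)^{30x}\le k^{-0.4x}$ when $x\le nk^{-1.05}$. For Property
\ref{G5}, there are $e^{O_*(a)}$ sets $T$, and each fails with probability
$e^{-\Omega(n/\La^2)}$.

For Properties \ref{G3} and \ref{G4} we follow \cite{WZ}, with Theorem
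\ref{t:CPS} as a sharper input. Let $n/\La^{103}\le N\le n$. By that theorem,
w.h.p. $\mathcal G(N,p)$ can be colored with
\[
\frac Na\Big(1+O\Big(\frac{1+\ln(n/N)}{\La}\Big)\Big)
\]
colors. By vertex exposure, with probability $1-e^{-\Omega(N/\La^2)}$ all but
$N/\La$ vertices can be so colored. Apply this to the non-neighbors of $X$, of
which there are at least $n/3$ with probability $1-e^{-\Omega(n)}$. There are
$e^{O(a)}$ choices of $X$, so Property \ref{G4} follows. Next take
$N=n/\La^{103}$ and $N'=n/\La^{50}$ in Theorem \ref{t:Bol}. A fixed $N'$-set
then violates Property \ref{G3} with probability $e^{-\Omega(n\La)}$, and there
are at most $2^n$ such sets.

The expected number of configurations violating Property \ref{G6} for a given
$j$ is at most
\[
\exp\big(a\La\tau_j^{-3/2}+O(\tau_j^{-7/4}a\ln\La)-\tau_j^{-1.74}a\La/2\big)
\le e^{-a},
\]
because $\tau_j^{-0.01}\le\La^{0.6}$.
\end{proof}

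Property \ref{G2} shows that $G[X]$ is $O(p|X|+\La)$-degenerate, so its choice
number is $O(p|X|+\La)$. For large sets, the two-stage coloring used in
\cite{KV,WZ} does better.

\begin{cor}\label{c:greedy}
If $G\in\Gamma$, then $\ch(G[X])\le|X|/\alpha+k/\La^{20}$ for every
$X\subseteq V$.
\end{cor}
\begin{proof}
While some color lies in the lists of $n/\La^{50}$ uncolored vertices, use it
on an independent set of size $\alpha$ and discard it. Then split the remaining
colors at random into two halves. We may assume that each uncolored vertex has
exactly $m=k/(3\La^{20})$ colors in each half. Let each such vertex choose a
random color from its first half. By Property \ref{G2}, the expected number of
monochromatic edges is $O(nd\La^{-50}/m)=O(n\La^{-29})$. Their endpoints induce
an $O(d\La^{-29})$-degenerate graph, which we recolor from the second half.
\end{proof}

\subsection{Counting tuples of colorings}
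Fix a prime $n'\in[n,2n]$. A \emph{progression} is the intersection of $V$ with
an arithmetic progression modulo $n'$. A \emph{description} of a set $W$ is a
partition of $W$ into the following parts: at most $k$ independent sets $W_i$
of size at most $a$, a subset $W'$ of a progression $Z$, and an arbitrary set
$W''$. Its \emph{cost} is
\[
\sum_i\big(2a+\La(a-|W_i|)\big)+\ln\binom{|Z|}{|W'|}+\ln\binom n{|W''|}.
\]

For a tuple $\vec\sigma\in([q]^S)^r$, let $\unc(\vec\sigma)$ be the fraction of
pairs in $S$ that are monochromatic in none of its $r$ members. For each
$S,q,r$ fix, independently of the graph, a family of probability distributions
$Q$ on $([q]^S)^r$ with \emph{lengths} $|Q|$ satisfying $\sum_Qe^{-|Q|}\le1$.
The families we need are given in the proof of Lemma \ref{l:states}. From now
on, $\pi_1,\dots,\pi_n$ are uniformly random orders of $V$, independent of each
other and of the graph.

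\begin{lem}\label{l:count}
W.h.p. the following holds. Let $S$ be an initial segment of some $\pi_i$ minus
a set with a description of cost $H$, let $q,r\le2k$, and let $Q$ belong to the
family. Then, summing over $r$-tuples of proper colorings of $G[S]$,
\[
\sum_{\vec\sigma}Q(\vec\sigma)\unc(\vec\sigma)^{-e(S)}\le\exp(H+|Q|+\sqrt n).
\]
\end{lem}
\begin{proof}
Fix $S$. Given $e(S)$, a tuple is proper with probability at most
$\unc(\vec\sigma)^{e(S)}$, so the left side has expectation at most one. It is
independent of the edges inside the sets $W_i$. For $x\le a$, the expected
number of independent $x$-sets is at most
\[
\exp\big(x\ln(en/x)-px(x-1)/2\big)\le\exp\big(2a+\La(a-x)\big).
\]
There are at most $n^{k+10}$ choices for the segment, $q$, $r$, $Z$ and the
sizes of the parts. Hence the sum of the left sides, weighted by $e^{-H-|Q|}$,
over all choices has expectation at most $n^{k+10}$. Apply Markov's inequality.
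\end{proof}

\section{Coloring from almost identical lists}\label{s:core}
\subsection{The procedure}
Let $L(v)\subseteq[q]$ for $v\in V$. A \emph{hole} is a pair $(v,c)$ with
$c\in[q]\setminus L(v)$. For an integer $s$, which will measure the number of
colors to spare, put
\[
I=s\ln(k/s),\qquad\Delta=sa\min\{\La,\ln^3(k/s)\}.
\]

\begin{defn}
An \emph{instance} is a tuple $(q,s,L,U)$, where $U\subseteq V$, such that:
\begin{enumerate}
\item[\rm(I1)] $C_0/2\le s\le k\La^{-1/10}$, $q=(1+o(1))k$ and $|U|\le Ia$;
\item[\rm(I2)] there are at most $2sn$ holes, with at most $2\delta n$ for each
color and at most $k(s/k)^{0.4}$ for each vertex;
\item[\rm(I3)] $\varrho(S):=\ln q-e(S)/(q|S|)\ge s\La/k$ for all
$S\subseteq V\setminus U$ with $|S|\ge n/2$;
\item[\rm(I4)] $U$ has a description of cost at most $0.65\,sa\La$.
\end{enumerate}
\end{defn}
Note that $C_0\La/3\le I\le s\La$, that $Ia\le\Delta=o(n)$, and that
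$sa=o(\Delta)$. Our aim is to color almost all of $V\setminus U$.

\paragraph{Weights.}
Put $b=1-1/q$, $\kappa=\La^{1.8}$ and $g=a(1/\La+s/k)/100$. For a parameter
$B\ge1$, define $\varphi$ by $\varphi(0)=0$ and
\[
\varphi'(x)=\max\{-B,\min\{B,\kappa x/a\}\}+10Bx_+/g .
\]
Then
\begin{equation}\label{e:phi}
\varphi(x)\ge\tfrac12\min\{\kappa x^2/a,\,B|x|\}+5Bx_+^2/g .
\end{equation}
Let $S$ be a set of $t$ vertices. For a proper coloring $\sigma$ of $G[S]$ from
the lists $L$, put $z_c(\sigma)=|\sigma^{-1}(c)|-t/q$. Give $\sigma$ weight
zero if some $z_c(\sigma)>g$, and otherwise weight
\[
\exp\sum_c\Big(\frac p2z_c(\sigma)^2-\varphi(z_c(\sigma))\Big).
\]
The first term cancels the preference of a new vertex for small classes, and
$\varphi$ replaces it by a preference that we control. Let $Z(S)$ be the total
weight. The \emph{deficit} of $S$ is
\[
D=t\ln q+e(S)\ln b-\ln Z(S).
\]
If $Z(S)>0$, the weights define a random coloring, which we split into states
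as in Section \ref{s:states}.

Call $S$ \emph{early} if $\ln q-pt/(2q)\ge\La^{1/20}-1$, and \emph{late} if
$\ln q-pt/(2q)<\La^{1/20}$. We use two settings:
\[
\begin{array}{lll}
\text{early $S$:}& B=\beta,&\hD=D_++sa;\\[2pt]
\text{late $S$:}& B=10^4\Delta/(sa),&\hD=\Delta\ln\La.
\end{array}
\]
The two ranges overlap so that we can pass from one setting to the other.

Let $\tau=\La^{-20}$. In a state with marginals $\mu_u(c)$, call $(u,c)$
\emph{large} if $\mu_u(c)\ge\tau$. Put $x_u(c)=-1/q$ for large pairs and
$x_u(c)=\mu_u(c)-1/q$ for the others. Let $z_c$ be the mean of $z_c(\sigma)$ in
the state, and define
\[
P=\sum_c\varphi(z_c),\quad
y_c=p\!\!\sum_{u:(u,c)\text{ large}}\!\!\mu_u(c),\quad
M=\frac1p\sum_cy_c,\quad A=\sum_{u,c}x_u(c)^2.
\]
A color is \emph{dropped} if $y_c>\beta$.

\paragraph{Tests.}
Let $v\notin S$ and $N=N(v)\cap S$. A \emph{sample} consists of a random state,
a random order of $N$, and independent colors drawn from the marginals $\mu_u$,
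$u\in S$. Let $T_c$ be the set of $u$ that drew $c$ and for which $(u,c)$ is
large. Let $T$ be the union of the $T_c$ over the colors that are not dropped.
The sample is \emph{regular} if the state is stable and
$|T_c|=y_c/p\pm n^{2/3}$ for all $c$. It is \emph{crowded} if it is not regular
or if $|N\cap T|>p|T|+k^{0.9}$. Let $\crowd(v)$ be the probability that the
sample is crowded.

Let $E$ be the exceptional set from Lemma \ref{l:exc}, taken to be empty if the
state is unstable or $|N|>2d$. Let $h(v)$ be the mean of $|E|$ over samples. By
Lemma \ref{l:exc} and convexity, given $G[S]$ and with the edges from $v$ to
$S$ random,
\begin{equation}\label{e:h}
\Ex\,n^{h(v)/50}\le2 .
\end{equation}

\paragraph{A run.}
Given an order of $V$, we go through $V\setminus U$ in this order. At first $S$
consists of the first $t_0=\lceil nk^{-0.4}\rceil$ vertices, and
$X=J=\emptyset$. We use the early setting until $S$ becomes late, and the late
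setting from then on. Let $R$ be the set of vertices of $V\setminus U$ not yet
examined. While $|R|>n/k^2$, we examine the next vertex $v$:
\begin{itemize}
\item if $h(v)\ge\delta k/4$, put $v$ in $X$;
\item otherwise, if $\crowd(v)\ge1/4$, put $v$ in $J$;
\item otherwise, add $v$ to $S$.
\end{itemize}
At the end we add $R$ to $J$. If $Z(S)=0$ at some point, the run is aborted.
Each decision depends on the graph only through $G[S\cup\{v\}]$.

\subsection{Stable states are almost uniform}
\begin{lem}\label{l:states}
Let $G\in\Gamma$, and assume the conclusion of Lemma \ref{l:count}. Consider a
run of an instance along some $\pi_i$, at a moment when
$|X\cup J|\le2\eps Ia/\La$ and $D\le\Delta/100$. Then every stable state
satisfies
\[
P\le\Delta,\qquad P+a\sum_c\min\{y_c,\La^{1/20}\}=O(\hD),\qquad
M=O(sa\La),\qquad A\le sa\La^{-5}.
\]
\end{lem}
\begin{proof}
The set $U\cup X\cup J$ has a description of cost at most $0.7sa\La$, by (I4).
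Taken as an arbitrary set, it has one of cost $O(sa\ln^2(k/s))$. So we may use
Lemma \ref{l:count} with $H=0.7\Delta$.

Fix a stable state $\nu$, and put
\[
n_c=t/q+z_c,\qquad N_{cc'}=\sum_u\mu_u(c)\mu_u(c'),\qquad p'=2e(S)/t^2 .
\]
Then $n_c\le t/q+g\le1.01a$. By Property \ref{G1}, $p'=p(1+O(k^{-0.1}))$. By
\eqref{e:phi},
\begin{equation}\label{e:mismatch}
pk^{-0.09}\sum_cz_c^2=o(P).
\end{equation}

Draw $\sigma^1,\dots,\sigma^r$ independently from $\nu$, where $r\le\La^{23}$.
We shall use $k^{O(1)}$ statistics of the form \eqref{e:conc}, in which the
sets $A_u$ for $\sigma^i$ may depend on the earlier colorings. W.h.p. all of
them are within $n^{0.95}$ of their conditional means. In particular, up to
negligible errors, the classes have sizes $n_c$, and class $c$ of $\sigma^i$
meets class $c'$ of $\sigma^j$ in $N_{cc'}$ vertices for $i\ne j$. Also
\[
\ln\nu(\sigma^i)\le D-t\ln q-e(S)\ln b+\frac p2\sum_cz_c^2-P+n^{0.96}.
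\]
Lemma \ref{l:count} bounds the expectation of
$Q(\vec\sigma)\unc(\vec\sigma)^{-e(S)}/\prod_i\nu(\sigma^i)$. So for each $Q$,
w.h.p.
\begin{equation}\label{e:master}
\ln\big(q^{rt}Q(\vec\sigma)\big)-e(S)\ln\frac{\unc(\vec\sigma)}{b^r}
\le0.7\Delta+|Q|+r\Big(D+\frac p2\sum_cz_c^2-P\Big)+o(a).
\end{equation}
We always bound the second logarithm by $\ln x\le x-1$.

\medskip\noindent\emph{Step 1: one and two colorings.}
For $r=1$ and uniform $Q$ we have $\unc-b=-\sum_cz_c^2/t^2$, up to a negligible
error. So \eqref{e:master} and \eqref{e:mismatch} give $P\le\Delta$.

For $r=2$, let $Q$ be uniform on the pairs with a given intersection matrix, so
that $|Q|=O(q^2\ln n)$. The error term in \eqref{e:master} allows a union bound
over these matrices. Let $m_0=t/q^2$, let $\Phi(x,m)=x\ln(x/m)-x+m$, and let
$K=\sum_{c,c'}\Phi(N_{cc'},m_0)$. For the matrix of the drawn pair,
$\ln(q^{2t}Q)=K+o(a)$ and
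$\unc-b^2\le(\sum N_{cc'}^2-2\sum z_c^2)/t^2$. We obtain
\begin{equation}\label{e:pair}
K-\frac{p'}2\sum_{c,c'}N_{cc'}^2\le0.72\Delta+O(a\La)\le0.75\Delta .
\end{equation}
The ratio $\Phi(x,m)/(x-m)^2$ decreases in $x$. Evaluating it at $x=0.98a$
gives
\begin{equation}\label{e:cell}
\Phi(x,m)\ge1.005\,\frac{p'}2(x-m)^2
\qquad(0\le x\le0.98a,\ 0<m\le2ak^{-0.99}).
\end{equation}
The matrix $(N_{cc'})$ is positive semidefinite with row sums $n_c$, so its
off-diagonal entries are at most $0.51a$. Let $\mF=\{c:N_{cc}>0.98a\}$,
$f=|\mF|$ and $q'=q-f$. We claim that
\begin{equation}\label{e:frozen}
f=O(\Delta/a).
\end{equation}

We may assume $f>0$, so that $t/q\ge0.97a$. As in \cite{AN}, we estimate the
left side of \eqref{e:pair} row by row. Let
$\theta=\min\{k^{0.01},1+f/(2q')\}$. Let $\lambda$ be the probability vector
that equals $\theta/q$ outside $\mF$ and is constant on $\mF$. Thus
$\lambda_c\ge1/(2q)$ for all $c$. Since $\sum_cn_c\ln(qn_c/t)\ge0$, the left
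side of \eqref{e:pair} is at least $\sum_c\Sigma_c$, where
\[
\Sigma_c=n_c\ln(q\lambda_c)+\sum_{c'}\Big(N_{cc'}\ln\frac{N_{cc'}}{n_c\lambda_{c'}}
-\frac{p'}2N_{cc'}^2\Big).
\]
For $c\notin\mF$, \eqref{e:cell} gives
$\Sigma_c\ge n_c\ln\theta-O(a\La\theta/k)$.

For $c\in\mF$, put $w_c=n_c-N_{cc}\le0.03a$ and
$\varrho_c=\ln q-p'n_c/2=\varrho(S)-p'z_c/2$. Apply the log-sum inequality to
the off-diagonal entries, and bound the sum of their squares by $w_c^2$. This
gives
\begin{align*}
\Sigma_c&\ge(n_c-2w_c)\varrho_c+w_c\big(\ln(qw_c/n_c)-2-p'w_c\big)\\
&\ge(n_c-2w_c)\varrho_c+p'w_c^2-O(a/k).
\end{align*}
The second inequality holds because, by concavity, $\ln(qw/n_c)\ge2+2p'w$ for
$e^3n_c/q\le w\le0.03a$. Since $q'\theta\le q$, all the error terms total
$O(a\La)$. Hence
\begin{equation}\label{e:rows}
\sum_{c\in\mF}\big((n_c-2w_c)\varrho_c+p'w_c^2\big)
+\ln\theta\sum_{c\notin\mF}n_c\le0.78\Delta .
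\end{equation}
By (I3) and $z_c\le g$, we have $\varrho_c\ge0.98\varrho(S)-0.011$. If
$\varrho(S)\ge1$, then \eqref{e:frozen} follows at once. If $f\le0.9q$, the
first sum in \eqref{e:rows} is at least $-0.012fa$, and the second term is at
least $0.9q'a\cdot f/(6q')$. Again \eqref{e:frozen} follows.

It remains to rule out the case $f>0.9q$ and $\varrho(S)<1$. Here we are in the
late setting, so $P/B\le10^{-4}sa$, and $\ln\theta\ge1$. For $c\in\mF$,
\[
(n_c-2w_c)\varrho_c+p'w_c^2\ge0.95a\varrho(S)-\frac{p't}{2q}z_c-p'z_c^2 .
\]
By \eqref{e:phi},
\[
p'\sum_cz_c^2\le5\La\Big(\frac P\kappa+\frac PB\Big),\qquad
\sum_{c\notin\mF}|z_c|\le\frac{2P}B+\sqrt{2q'aP/\kappa}.
\]
Using $\sum_cz_c=0$ and (I3), we see that the left side of \eqref{e:rows} is at
least
\[
0.84sa\La+0.9q'a\ln\theta-2\La\sqrt{2q'a\Delta/\kappa}.
\]
The last two terms sum to at least $-3\La^{0.2}\Delta/\ln\theta$. This is
$-o(sa\La)$ if $\ln(k/s)\le\La^{1/4}$. It is also $-o(sa\La)$ if
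$\ln(k/s)>\La^{1/4}$ and $q'\le\sqrt{sk}$, since then
$\ln\theta\ge\La^{1/4}/3$. In the remaining case
$s/q'\le\exp(-\La^{1/4}/2)$, and the two terms have a positive sum. Each case
contradicts \eqref{e:rows}, so \eqref{e:frozen} is proved.

Now $\sum N_{cc'}^2=\sum(N_{cc'}-m_0)^2+t^2/q^2$. So \eqref{e:pair},
\eqref{e:cell} and \eqref{e:frozen} give the first of the following bounds, and
the first implies the second:
\begin{equation}\label{e:K}
K=O(\La\Delta),\qquad|\{c:N_{cc}\ge\tau_0a/4\}|=O(\Delta/a).
\end{equation}

\medskip\noindent\emph{Step 2: large marginals.}
From now on $r=\lceil\La^{22}\rceil$. Call $(c,c')$ \emph{heavy} if
$N_{cc'}\ge a\La^{-30}$. Let $A^i_u$ be the set of colors $c$ such that $(u,c)$
is large or $(c,\sigma^j(u))$ is heavy for some $j<i$. Put
\[
Y^i_c=|\{u:\sigma^i(u)=c\in A^i_u\}|,\qquad Y^i=\sum_cY^i_c .
\]
Suppose that a pair of vertices has color $c$ in $\sigma^i$ and color $c'$ in
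$\sigma^j$, where $j<i$. Then either $(c,c')$ is not heavy, or both vertices
are counted by $Y^i_c$. Since $b^r\ge1-r/q+\binom r2/q^2-r^3/q^3$, it follows
that, up to negligible errors,
\[
t^2(\unc-b^r)\le-r\sum_cz_c^2+r^2\!\!\sum_{\text{not heavy}}\!\!(N_{cc'}-m_0)^2
+\sum_{i,c}(Y^i_c)^2+\frac{r^3t^2}{q^3}.
\]
The sum over pairs that are not heavy is $O(a\La^{-30}K)$. Dividing
\eqref{e:master} by $r$, and using \eqref{e:mismatch} and \eqref{e:K}, we get
\begin{equation}\label{e:many}
\frac{\ln(q^{rt}Q(\vec\sigma))-|Q|}r+\frac P2
\le D+\frac{p(1+k^{-0.05})}{2r}\sum_{i,c}(Y^i_c)^2+o(sa).
\end{equation}
The cost of describing $S$ has now become negligible.

Let $Q$ choose the colorings in turn, coloring the vertices independently. In
the $i$-th coloring, $u$ receives $c$ with probability proportional to
$1+q\La^{-53}\mathbf 1[c\in A^i_u]$. This distribution is specified by the
large pairs and the heavy pairs, so we can take $|Q|\le4\La M/\tau+o(a)$. Up to
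negligible errors, $Y^i\ge M$, and $Y^i\ge\sum_{\text{heavy}}N_{cc'}$ for
$i\ge2$. Hence $|Q|\le\sum_iY^i+o(a)$ and
$\La^{-53}\sum_u|A^i_u|\le Y^i+o(a)$. So \eqref{e:many} yields
\begin{equation}\label{e:large}
\frac1r\sum_{i,c}Y^i_c\Big(\La-60\ln\La-\frac p2Y^i_c\Big)+\frac P2\le D+o(sa).
\end{equation}

We show next that $Y^i_c\le a/2$ whenever $N_{cc}<\tau_0a/4$. We split the
conditional mean $\sum_{u:c\in A^i_u}\mu_u(c)$ according to the size of the
marginals. Those above $\tau_0$ contribute at most $a/4$. Those below
$\La^{-60}$ contribute $O(\La^{-60}\cdot ra\La^{30})=o(a)$. For the others, it
suffices to show that the marginals in $(\tau_{j+1},\tau_j]$ sum to less than
$\phi a$, where $\phi=\tau_j^{1/200}$ and $\tau_j\ge\La^{-60}$.

If not, choose a set of such vertices whose marginals sum to $\phi a+O(1)$. It
has at most $a\tau_j^{-3/2}$ elements. Intersect it with class $c$ of
$r'=\lceil\tau_j^{-7/4}\rceil$ fresh colorings drawn from $\nu$. By
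\eqref{e:conc}, w.h.p. we get independent sets of size $(1+o(1))\phi a$, with
pairwise intersections at most $(1+o(1))\tau_j\phi a$. They cover at least
$r'\phi^2a^2/4$ pairs, contrary to Property \ref{G6}.

By \eqref{e:K}, therefore, only $O(\Delta/a)$ colors have $Y^i_c>a/2$. For such
a color, $Y^i_c\le t/q+g$ and (I3) show that its term in \eqref{e:large} is at
least $a\La^{1/20}/3$ if $S$ is early, and at least $-O(a\ln\La)$ if $S$ is
late. Every other term is at least $\La Y^i_c/3$, and so at least $ay_c/6$ up
to a negligible error. This proves the second assertion of the lemma. It also
gives $r^{-1}\sum_iY^i=O(\Delta)$, and hence the third.

\medskip\noindent\emph{Step 3: small marginals.}
We now know that the right side of \eqref{e:many} is $O(sa\La^2)$. Let
$\theta=\La^{-8}$ and $C^i_u=\{\sigma^j(u):j<i\}$. Use the distribution $Q$, of
length $O(1)$, in which $u$ receives $c$ in the $i$-th coloring with
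probability
\[
\frac1q\Big(1+\theta\big(\mathbf 1[c\in C^i_u]-|C^i_u|/q\big)\Big).
\]
Put $m=i-1$ and $W_i=|\{u:\sigma^i(u)\in C^i_u\}|-mt/q$. By
$\ln(1+x)\ge x-x^2$, the $i$-th coloring contributes at least
$(\theta-2\theta^2)W_i-O(\theta^2ra)$ to $\ln(q^{rt}Q)$. Up to a negligible
error, $W_i=\sum_{u,c}F(\mu_u(c))-mt/q$, where $F(x)=x(1-(1-x)^m)$. This
follows by applying \eqref{e:conc}, which holds equally for sums with
coefficients in $[0,1]$, to one coloring at a time.

For $m\ge1$ we have $F''\ge m$ on $[0,1/(4m)]$ and $F(x)\ge x/5$ on
$[1/(4m),1]$, while $F'(1/q)\le2m/q$. So $F$ lies above its tangent at $1/q$.
If $m\ge1/\tau$ and $x<\tau$, it exceeds the tangent by at least
$(x-1/q)^2/(6\tau)$. Also $qF(1/q)\ge m/q-m^2/q^2$. Thus, up to negligible
errors, $W_i\ge0$ for all $i$ and $W_i\ge A/(6\tau)$ for $i\ge1+1/\tau$. Now
\eqref{e:many} gives
\[
A=O(\tau)\big(sa\La^2/\theta+\theta ra\big)\le sa\La^{-5}.\qedhere
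\]
\end{proof}

\subsection{Adding a vertex}
Fix $G\in\Gamma$ and an instance. Let $\delta_cn$ be the number of holes of
color $c$. By Hoeffding's and Chernoff's inequalities, with probability at
least $1-n^{-3}$ a random order has the following properties.
\begin{enumerate}
\item[(R1)] Every vertex has at most $2pt_0$ neighbors among the first $t_0$
vertices of $V\setminus U$.
\item[(R2)] Whenever $|R|\ge n/k^2$, for each $c$ the fraction of vertices of
$R$ with a hole at $c$ is at most $2\delta_c+n^{-0.1}$.
\item[(R3)] Whenever $|R|\ge n/\La^{10}$, the densities of each $N(u)$ in $R$
and in $V\setminus U$ differ by at most $pk^{-1/3}$. Moreover, for every $T'$
with $|T'|\le2\beta/p$, the fraction of $R$ with no neighbor in $T'$ is at
least $e^{-p|T'|}-o(1)$.
\end{enumerate}
The last statement uses Property \ref{G5} and $|U|=o(n)$. Call a function of
$|R|$ \emph{summable} if its sum over $n/k^2\le|R|\le n$ is $o(sa)$.

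\begin{lem}\label{l:step}
Suppose that, at some moment of a run, $R$ satisfies {\rm(R2)} and {\rm(R3)}
and $D\le\Delta/100$. Suppose also that all stable states satisfy the
conclusions of Lemma \ref{l:states} and $P\le10^{-4}Bsa$. Then there is a
function $w$ on $R$, with $|w|\le k^{10}$, such that examining $v$ next
increases $D$ by at most $w(v)+O_*(Bh(v)/k)$. Up to a summable term, the mean
of $w$ over $R$ is at most $O(\hD/n)$ in the early setting and at most
$O(\La^{0.9}\hD/n)$ in the late setting. The mean of $\crowd$ over $R$ is at
most $sak^{-0.7}/|R|+n^{-0.08}$.
\end{lem}
\begin{proof}
In a regular sample $|T|=O(sa\La)$. By Property \ref{G1}, only
$O(d|T|k^{-1.8})$ vertices have more than $p|T|+k^{0.9}$ neighbors in $T$. This
proves the last assertion.

\medskip\noindent\emph{Step 1: the weight of an extension.}
Fix a regular sample. Put
\[
\zeta_c=-\varphi'(z_c)+\frac1q\sum_{c'}\varphi'(z_{c'}),
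\]
so that $\sum_c\zeta_c=0$ and $|\zeta_c|\le22B$. Call $c$ \emph{full} if
$z_c\ge0.9g$, and let $f$ now denote the fraction of full colors. Write
$\langle\cdot\rangle$ for the average over the colors that are not full. Since
$qg\ge sa/101$, \eqref{e:phi} shows that the average of $(z_c)_+$ is at most
$g/10$. Hence $f\le1/9$, and $\zeta_c\le-7B$ for full $c$. It follows that
\begin{equation}\label{e:full}
\langle\zeta\rangle\ge0,\qquad\ln(1-f)+\langle\zeta\rangle\ge f .
\end{equation}

For $v\in R$ and $N=N(v)\cap S$, put
\[
\xi_c=\frac1b\sum_{u\in N}x_u(c)-p\sum_{u\in S}x_u(c),\qquad
\bar\xi=\frac1q\sum_c\xi_c,\qquad
\Xi=\frac1q\sum_c\Big(\xi_c^2+\sum_{u\in N}x_u(c)^2\Big).
\]
By Property \ref{G1}, $\sum_v\Xi=O(\La A)$. So the mean of $\La\Xi$ over $R$ is
$O(sa\La^{-3}/|R|)$, which is summable.

Extending a typical coloring of the state by giving $v$ a color $c$ that is not
full multiplies its weight by $\exp(pz_c+\zeta_c\pm n^{-0.04})$. We estimate
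the probability that the extension is proper by Lemma \ref{l:exc}. The product
of $1-\mu_u(c)$ over the large pairs with $u\in N$ is the probability that
$N\cap T_c=\emptyset$. For the other pairs,
$(1-\mu_u(c))/b\ge\exp(-x_u(c)/b-x_u(c)^2)$. Finally
$z_c\ge\sum_{u\in S}x_u(c)$. Therefore
\begin{equation}\label{e:ratio}
\frac{Z(S\cup\{v\})}{Z(S)\,qb^{|N|}}\ge\Ex\,\Psi-n^{-0.02}.
\end{equation}
Here the expectation is over samples, $\Psi=0$ for irregular samples, and
otherwise
\[
\Psi=(1-f)\Big\langle\mathbf 1[c\in L(v),\,N\cap T_c=\emptyset]\,
(1-\mu_E(c))_+\,e^{\zeta_c-\xi_c-\sum_{u\in N}x_u(c)^2}\Big\rangle,
\]
where $\mu_E(c)=\sum_{u\in E}\mu_u(c)$.

\medskip\noindent\emph{Step 2: Jensen's inequality.}
We choose weights $\psi_c$ that have mean one over $v\in R$. For a color that
is not dropped, let $\rho_c$ be the fraction of $v\in R$ with $c\in L(v)$ and
$N\cap T_c=\emptyset$, and put
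\[
\psi_c=\mathbf 1[c\in L(v),\,N\cap T_c=\emptyset]/\rho_c .
\]
For dropped colors put $\psi_c=0$. If $|R|<n/\La^{10}$, we use $\rho_c=1$
instead. By (R2) and (R3),
$\rho_c\ge e^{-2y_c}-2\delta_c-2n^{-0.1}$: use the degree estimate when
$y_c\le0.1$, and the last part of (R3) otherwise. Since $\delta$ is small in
terms of $\beta$,
\begin{equation}\label{e:rho}
\psi_c\le2e^{2\beta},\qquad\ln(1/\rho_c)=O(y_c+\delta_c+n^{-0.1}).
\end{equation}

Let $\dev=\langle|\psi-1|\rangle$. If the sample is not crowded, then
\[
\dev=O_*\big((s/k)^{0.4}+k^{-0.1}+\hD/n\big),\qquad\text{so}\qquad
B\dev=o(1).
\]
In the late setting this uses $s/k=O(\La^{-0.95})$, which follows from (I3).

Call the sample \emph{good} if it is not crowded and $|E|<\delta k$. For a good
sample put $\psi'_c=\psi_c\mathbf 1[\mu_E(c)\le1/2]$. Since
$\sum_c\mu_E(c)=|E|$, this changes at most $2|E|$ weights, and
$\langle|\psi'-1|\rangle\le1/2$. We apply
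\[
\ln\big\langle\mathbf 1[\psi'>0]e^F\big\rangle
\ge\ln\langle\psi'\rangle+\frac{\langle\psi'(F-\ln\psi')\rangle}{\langle\psi'\rangle}
\]
with $F_c=\zeta_c-\xi_c-\sum_{u\in N}x_u(c)^2-2\mu_E(c)$. Let
$\zeta'=\zeta-\langle\zeta\rangle$. Up to errors $O_*(B|E|/k)$, we have
\begin{align*}
\ln\langle\psi'\rangle&\ge-2\dev,\\
\langle\psi'(\ln\psi'+2\mu_E)\rangle/\langle\psi'\rangle
&\le2\langle\psi\ln\psi\rangle,\\
\langle\psi'\zeta\rangle/\langle\psi'\rangle
&\ge\langle\zeta\rangle+\langle(\psi-1)\zeta'\rangle-O_*(B\dev^2),\\
\Big\langle\psi'\Big(\xi+\sum_{u\in N}x_u^2\Big)\Big\rangle\Big/\langle\psi'\rangle
&\le\bar\xi+\La\Xi+O_*\big((\dev+f)/\La\big).
\end{align*}
For the last line, extend $\psi'$ by zero to the full colors and normalize it
to have average one over $[q]$. Its mean squared distance from $1$ is then
$O_*(\dev+f+|E|/k)$, and we use $xy\le x^2/\La+\La y^2$. Together with
\eqref{e:full}, these bounds show that for good samples
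\[
-\ln\Psi\le W+O_*(B|E|/k),
\]
where
\[
W=4\dev+2\langle\psi\ln\psi\rangle-\langle(\psi-1)\zeta'\rangle+\bar\xi+\La\Xi .
\]
Put $W=0$ for irregular samples. Always $W\ge-O_*(B)$. For good samples,
$W\le O_*(B)+2\La\Xi$. They also satisfy $\Psi\ge k^{-O_*(1)}$, since
$\sum_c\sum_{u\in N}\mu_u(c)\le2d$ and a fixed positive fraction of the colors
have $\psi'_c>0$.

If $v$ is added to $S$, a sample fails to be good with probability at most
$\crowd(v)+h(v)/(\delta k)\le1/2$. By \eqref{e:ratio} and Jensen's inequality
over the good samples, $D$ increases by at most $w(v)+O_*(Bh(v)/k)$, where
\[
w(v)=\Ex[W+2\La\Xi]+O_*(B\crowd(v))+n^{-0.01}.
\]
If $v$ is put in $X$ or $J$, then $D$ does not change, and the same bound is
nonnegative once the implicit constants are large enough.

\medskip\noindent\emph{Step 3: averaging over $R$.}
It remains to average $W$ over $v\in R$ for a fixed regular sample. Let $m_u$
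be the sum of the large marginals at $u$. Then
\[
q\bar\xi=pM-b^{-1}\sum_{u\in N}m_u .
\]

Suppose first that $|R|<n/\La^{10}$. Then
$W\le O(B)\dev+|\bar\xi|+\La\Xi$. By Property \ref{G1} and (R2), the mean of
$\dev+|\bar\xi|$ is $O\big(s\La^2+\sqrt{dsa\La/|R|}\big)/k$. Multiplied by
$B=O(\La)$, this is summable over the range in question.

Now let $|R|\ge n/\La^{10}$. By (R3) and Property \ref{G1}, the mean of
$\bar\xi$ is $O\big(pMk^{-1/3}+\sqrt{dM|U|}/n\big)/k$, which is summable. For a
color that is not dropped, $\psi_c$ has mean $1$, $|\psi_c-1|$ has mean
$2(1-\rho_c)$, and $\psi_c\ln\psi_c$ has mean $\ln(1/\rho_c)$. There are
$O(\hD/(\beta a))$ dropped colors. By \eqref{e:rho} and Lemma \ref{l:states},
the first three terms of $W$ therefore have mean at most
\[
O(\hD/n)+\frac2q\sum_{c\text{ dropped}}(\zeta_c)_+ .
\]
In the early setting $\zeta_c\le22\beta$, so this is $O(\hD/n)$, with a
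constant that does not depend on $\beta$. In the late setting, the definition
of $\varphi$, \eqref{e:phi} and the Cauchy--Schwarz inequality give
\[
\zeta_c\le\sqrt{2\kappa\varphi(z_c)/a}
+O\big(\sqrt{\kappa P/n}+\sqrt{\La BP/n}\big).
\]
Since $BP=o(n)$, the sum over the dropped colors is $O(\sqrt\kappa\,\hD/a)$, as
required.
\end{proof}

\subsection{The outcome of a run}
The next lemma contains the union bound over list assignments.

\begin{lem}\label{l:union}
W.h.p. the following hold for all $q,s,L$ satisfying {\rm(I1)} and {\rm(I2)}.
\begin{enumerate}
\item[\rm(a)] For every $U$ and $i$, the run along $\pi_i$ satisfies
$\sum_vh(v)=O(\gamma In/\La)$.
\item[\rm(b)] Let $U_1,\dots,U_m$ be sets of size at most $Ia$. Suppose that
the run with $U_i$ along $\pi_i$ produces sets $X_i,J_i$ of size at most $Ia$,
that $|X_i|\ge sa/\sqrt k$, and that $X_1\cup\dots\cup X_{i-1}\subseteq U_i$,
for each $i\le m$. Then $\sum_i|X_i|\le\eps Ia/\La$.
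\end{enumerate}
\end{lem}
\begin{proof}
Fix the orders. For given $q$ and $s$ there are $e^{O(In)}$ choices of $L$ and
$U$. Each step of a run examines fresh edges, so \eqref{e:h} gives
$\Ex\,n^{\sum_vh(v)/50}\le2^n$. Part (a) follows from Markov's inequality and
$\ln n\ge\La/\gamma$.

For (b), fix $L$ and candidates for all the sets $U_i,X_i,J_i$. For every
$v\in X_i$ these determine the set $S$ at the moment when $v$ is examined, and
this set avoids $X_1\cup\dots\cup X_i$. Expose first the graph outside
$\bigcup_iX_i$, and then the vertices of $X_m,X_{m-1},\dots,X_1$ one at a time.
When $v$ is exposed, its graph $G[S]$ is already known and its edges to $S$ are
fresh. By \eqref{e:h}, $h(v)\ge\delta k/4$ has conditional probability at most
$2n^{-\delta k/200}$.

There are $e^{O(Ia\La)}$ choices for $(U_i,X_i,J_i)$, and
$Ia\La=o(k|X_i|)$. So the probability that (b) fails for given $q$ and $s$ is
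at most
\[
e^{O(In)}\,n^{-\delta k\eps Ia/(500\La)}
\le\exp\Big(O(In)-\frac{\delta\eps}{500\gamma}In\Big)\le e^{-n}.\qedhere
\]
\end{proof}

Let $\mathcal E$ be the event that $G\in\Gamma$ and that the conclusions of
Lemmas \ref{l:count} and \ref{l:union} hold. A run \emph{succeeds} if it ends
with $Z(S)>0$, $|X|\le\eps Ia/\La$ and $|J|\le sa/\sqrt k$.

\begin{prop}\label{p:run}
Fix $G$, the orders $\pi_1,\dots,\pi_{i-1}$, and an instance. The probability
that $\mathcal E$ holds and the run along $\pi_i$ does not succeed is at most
$n^{-2}$.
\end{prop}
\begin{proof}
Given the past, the next vertex is uniform in $R$. At steps where the
hypotheses of Lemma \ref{l:step} fail, put $w=0$. By Azuma's inequality, with
probability $1-n^{-3}$ all partial sums of $w(v)$ and of $\crowd(v)$ along the
run are within $n^{2/3}$ of the sums of their conditional means. Assume this,
together with (R1)--(R3) and $\mathcal E$. By Lemma \ref{l:union}(a),
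$|X|\le\eps Ia/\La$ throughout.

We first show that the initial set has deficit $O(sa)$. Color it greedily,
giving each vertex a uniformly random admissible color. Let $v$ have $\eta_v$
holes and $\ell_v\le2pt_0$ earlier neighbors. It has at least
$q-\eta_v-\ell_v$ choices. By Azuma's inequality, w.h.p.
\[
\max_c|z_c(\sigma)|\le3ak^{-0.4},\qquad
\sum_c|z_c(\sigma)|\le\frac2q\sum_v(\eta_v+\ell_v)+qn^{2/3}
=O(sa+a\La k^{0.2}).
\]
In the early setting $\varphi(x)\le\kappa x^2/a$, so these colorings have
weight at least $e^{-o(sa)}$. Their number is at least
$\frac12\prod_v(q-\eta_v-\ell_v)$. Hence
\[
D\le o(sa)+\sum_vO(\eta_v/q+\ell_v^2/q^2)=O(sa).
\]

We now show by induction along the run that the hypotheses of Lemmas
\ref{l:states} and \ref{l:step} continue to hold. While they do, the bound on
$\crowd$ gives $|J|\le sa/(2\sqrt k)$.

In the early setting, the terms $O_*(Bh(v)/k)$ sum to $O_*(\gamma sa)\le sa$.
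So at every step $D$ is at most $O(sa)$ plus $O(1/n)$ times the sum of the
earlier values of $D_+$. By Gr\"onwall's inequality $D=O(sa)$, and then
$P=O(sa)$ in every stable state. These constants are absolute. So for large
$\beta$ we have $P\le10^{-4}\beta sa$, as the induction requires.

When we pass to the late setting, $\varphi$ grows by a factor of at most
$10^4\Delta/(\beta sa)$. At least half of the weight lies on colorings with
$\sum_c\varphi(z_c(\sigma))=O(sa)$. So the new deficit is
$O(\Delta/\beta)\le\Delta/1000$. There remain $O(n\La^{-0.95})$ steps. Indeed,
$S$ is late, so $t\ge qa(1-O(\La^{-0.95}))$, while (I3) and Property \ref{G1}
give $|V\setminus U|\le qa(1+O(1/\La))$. By Lemma \ref{l:step}, these steps
increase $D$ by at most
\[
O(\La^{-0.05}\Delta\ln\La)+o(sa)+O_*(\gamma\Delta)\le\Delta/1000 .
\]
Thus $D\le\Delta/100$ to the end, and $P\le\Delta=10^{-4}Bsa$ by Lemma
\ref{l:states}. In particular $Z(S)>0$. Adding the last $n/k^2$ vertices to $J$
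leaves $|J|\le sa/\sqrt k$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}
Fix $G\in\Gamma$ and an assignment of lists of size $k_0=\lceil k\rceil+C_0$.
Let $f_c$ be the fraction of the lists that contain $c$, so $\sum_cf_c=k_0$.
The two lemmas below are deterministic.

\begin{lem}\label{l:far}
If $\sum_cf_c(1-f_c)\ge k\La^{-1/5}$, then $G$ can be colored from the lists.
\end{lem}
\begin{proof}
Put $\theta=\La^{-1/2}$ and $m=\lceil k_0(1+\La^{-1/5}/4)\rceil$. We first find
$m$ disjoint groups of colors such that each group meets at least $\theta n$
lists and has at most $\sqrt k$ colors in any one list.

If $m$ colors have $f_c\ge\theta$, take them as singletons. Otherwise the
hypothesis gives $\sum_{f_c<\theta}f_c\ge k\La^{-1/5}/3$. Distribute the colors
with $f_c<\theta$ at random among $10k_0$ groups. The number of lists met by a
given group has mean at least $n\La^{-1/5}/70$. By the Efron--Stein inequality,
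its variance is at most $\theta n^2/10$. The inequalities of Chebyshev and
Chernoff now show that w.h.p. at least half of the groups are as required.

Select each of the $m$ groups with probability $\theta/4$. By Hoeffding's
inequality, we may assume that $\theta m/4\pm k^{0.9}$ groups are selected and
that they contain at most $\theta k_0/4+k^{0.9}$ colors of each list. For each
selected group in turn, color a new independent set of size $\alpha$ using the
colors of that group. Property \ref{G3} allows this, since at most $\theta n/2$
vertices are colored in total. By Corollary \ref{c:greedy}, the uncolored graph
has choice number at most
\[
n/\alpha-\theta m/4+k^{0.9}+k/\La^{20}\le k_0-\theta k_0/4-k^{0.9}.
\]
So it can be colored from the colors outside the selected groups.
\end{proof}

\begin{lem}\label{l:reduce}
Suppose that $\sum_cf_c(1-f_c)<k\La^{-1/5}$. Then there are $q,s,L$ and a set
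$U_0$ with the following property. For every $Y\subseteq V\setminus U_0$ with
$|Y|\le\eps Ia/\La$, there is a set $U\supseteq U_0\cup Y$ such that:
\begin{enumerate}
\item[\rm(a)] $(q,s,L,U)$ is an instance;
\item[\rm(b)] if all but $2sa/\sqrt k$ vertices of $V\setminus U$ can be
properly colored from $L$, then $G$ can be colored from the original lists.
\end{enumerate}
\end{lem}
\begin{proof}
Call $c$ \emph{common} if $f_c\ge1-\delta$, and \emph{rare} otherwise. Let
$q_0$ be the number of common colors, and let $\lambda_v$ be the number of rare
colors in the list of $v$. Both $|q_0-k_0|$ and the average of $\lambda_v$ are
$O_*(k\La^{-1/5})$.

\medskip\noindent\emph{Step 1: vertices with many rare colors.}
Let $\Theta$ be the least integer with $\Theta\ge k^{0.55}$ for which the set
$V_1=\{v:\lambda_v>\Theta\}$ has size at most $n(\Theta/k)^{1.2}$. Let
$\lambda$ be the average of $\min\{\lambda_v,\Theta\}$. By minimality, either
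$\Theta=\lceil k^{0.55}\rceil$ or $\lambda\ge k((\Theta-1)/k)^{2.2}$. In both
cases
\begin{equation}\label{e:Theta}
\Theta=O\big(k^{0.55}(\lambda+1)^{0.45}\big)=o(k).
\end{equation}
We have $\ch(G[V_1])=o(\Theta)$. This follows from Corollary \ref{c:greedy} if
$\Theta\ge k\La^{-10}$, and from Property \ref{G2} otherwise.

For each $v$, make $\min\{\lambda_v,\Theta\}$ of the pairs $(v,c)$ with $c$ a
rare color of its list \emph{active}. Set each rare color aside with
probability $\delta/20$, and deactivate its pairs. For some outcome, at least
$(1-\delta/5)\lambda n$ pairs stay active, and every vertex of $V_1$ has at
least $\delta\Theta/40$ colors set aside. Color $V_1$ with these colors. We
keep $V_1$ in the graph, pretend that its lists contain all common colors, and
restore its true coloring at the end.

Every vertex $v$ now misses at most $q_0-k_0+\min\{\lambda_v,\Theta\}$ common
colors. These numbers are nonnegative, and their average is
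$\eta=q_0-k_0+\lambda$.

\medskip\noindent\emph{Step 2: using the other rare colors.}
If $\lambda<1$, put $U_0=\emptyset$. Otherwise repeat the following at most
$\lfloor(1+\delta/2)\lambda\rfloor$ times. Take a color with at least
$n/\La^2$ active pairs, use it on an independent set of size $\alpha$, and
deactivate all pairs of this color and of these vertices. If all the
repetitions can be made, let $U_0$ be the colored set.

Suppose that we get stuck earlier. Each repetition deactivates at most
$(1-\delta)n+a\Theta$ pairs, so $N\ge\delta\lambda n/4$ active pairs remain.
Choose a random progression $Z$ of length $\xi n'$ with nonzero difference,
where $3200\le\xi\delta k/\Theta\le3300$. It contains a given vertex with
probability $\xi$, and two given vertices with probability at most $\xi^2$.
Pick each active pair $(v,c)$ with $v\in Z$ with probability $1/(4\Theta)$. The
expected number of picked pairs is $N'=\xi N/(4\Theta)$.

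Two picked pairs conflict if they have the same vertex, or the same color and
adjacent vertices. The expected number of conflicts of the first kind is at
most $N'/8$. By Property \ref{G2}, that of the second kind is
$O(N'\xi d/(\La^2\Theta))=o(N')$. So for some $Z$ we can properly color
$\lceil100\lambda a\rceil$ further vertices of $Z$. Let $U_0$ consist of these
vertices and the independent sets colored before.

Put $s_0=q_0-k+|U_0|/a$ and $s=\lfloor0.95s_0\rfloor$. In all cases
\[
C_0-2+\eta+\delta\lambda/4\le s_0=O_*(k\La^{-1/5}),
\]
and $s_0\ge99\lambda$ if $Z$ was used. The independent sets in $U_0$ cost
$O(\lambda a\ln\La)=o(sa\La)$. By \eqref{e:Theta},
$|Z|/(\lambda a)=O_*(k^{0.55})$, so the subset of $Z$ costs at most
$56\lambda a\La$. Hence $U_0$ has a description of cost at most $0.61sa\La$.
Also $|U_0|=O_*(sa)=o(Ia)$. Every vertex misses at most
$\eta+\Theta=o(k(s/k)^{0.4})$ common colors.

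\medskip\noindent\emph{Step 3: reserving common colors.}
Choose at random disjoint sets $\mathcal C_1,\mathcal C_2$ of common colors, of
sizes $m=\lceil\sqrt\eps I\rceil$ and $\lceil s_0/100\rceil$. A vertex misses
more than half of $\mathcal C_j$ with probability at most
$(4(s/k)^{0.4})^{|\mathcal C_j|/2}\le k^{-10}$. So we may fix the two sets such
that this happens, for $j=1$ or $j=2$, to at most $nk^{-9}$ vertices, and such
that the colors of $\mathcal C_1$ are missed $O(msn/k)$ times in total.

As in \cite{Luc91b,AK,BK}, enlarge the set of these vertices by repeatedly
adding any vertex with at least $60$ neighbors in it. By Property \ref{G2}, we
end with a $59$-degenerate set $V_2$ of size at most $2nk^{-9}$. Color $V_2$
from its common colors outside $\mathcal C_1\cup\mathcal C_2$. From the list of
each vertex outside $V_2$, delete the fewer than $60$ colors used on its
neighbors in $V_2$. As with $V_1$, we then pretend that the lists of $V_2$
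contain all common colors.

Identify $[q]$ with the common colors outside $\mathcal C_1\cup\mathcal C_2$,
and let $L$ be the current lists restricted to $[q]$. Then (I2) holds, and
every current list contains at least half of $\mathcal C_1$ and at least half
of $\mathcal C_2$.

\medskip\noindent\emph{Step 4: covering $Y$.}
We have $p|Y|\le2\eps I$, and $G[Y]$ is $O(\eps I+\La)$-degenerate. Both are
much smaller than $m$. So $Y$ can be colored greedily from its lists, using
$\mathcal C_1$, with classes $Y_c$ of size at most $1/p$.

We extend these classes one at a time. Take the set $W$ that Property \ref{G4}
gives for $Y_c$. Delete from it $U_0$, $Y$, the earlier extensions, and the
vertices that miss $c$. If $u_cn$ vertices are deleted, what is left contains
an independent set of size $a(1-O(1/\La+u_c))$. Add it to $Y_c$, stopping at
size $a$. We obtain disjoint independent sets $W_c\supseteq Y_c$,
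$c\in\mathcal C_1$, with
\[
\sum_c(a-|W_c|)=O\big(ma(1/\La+I/k)\big)=O(\sqrt\eps\,sa).
\]
Let $U=U_0\cup\bigcup_cW_c$. Then (I1) and (I4) hold, and
$q-k+|U|/a\ge0.97s_0$.

To check (I3), let $S\subseteq V\setminus U$ have size $t\ge n/2$. By Property
\ref{G1}, $e(S)\le pt^2/2+O((n-t)d^{2/3})+n^{2/3}$. Therefore
\[
\varrho(S)\ge\ln\frac qk+\frac\La q\Big(q-k+(1-k^{-0.3})\frac{n-t}a-o(1)\Big)
\ge\frac{s\La}k .
\]
Here we used $n-t\ge|U|$ and $\ln(q/k)\ge-O(m/k)-O_*(s/k)$. This proves (a).

For (b), consider any set of at most $2sa/\sqrt k$ vertices. By Property
\ref{G2}, it is $59$-degenerate if $s\le k^{0.4}$, and $o(s)$-degenerate
otherwise. So it can be colored from $\mathcal C_2$. Give each $W_c$ the color
$c$, and color $U_0$ as in Step 2. Finally, restore the coloring of $V_2$ and
then that of $V_1$. The result is a proper coloring from the original lists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
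For $q=\lfloor k-1\rfloor$, the expected number of proper $q$-colorings is at
most $q^n\exp(-p(n^2/q-n)/2)\le\exp(-a\La+d/2)=o(1)$. This gives the lower
bound.

For the upper bound, suppose that $G\in\Gamma$ and $\ch(G)>k_0$. Choose, as a
function of $G$ alone, lists of size $k_0$ from which $G$ cannot be colored. By
Lemma \ref{l:far}, Lemma \ref{l:reduce} applies to them.

Put $Y_1=\emptyset$. In round $i$, let $U_i$ be the set that Lemma
\ref{l:reduce} gives for $Y_i$, and perform the run of $(q,s,L,U_i)$ along
$\pi_i$. Let $X_i,J_i$ be the sets it produces, and put $Y_{i+1}=Y_i\cup X_i$.
Stop if the run does not succeed or if $|Y_{i+1}|>\eps Ia/\La$.

A successful run has $|X_i|\ge sa/\sqrt k$, since otherwise Lemma
\ref{l:reduce}(b) would color $G$ from the lists. So we stop within $n$ rounds.
If $\mathcal E$ holds, Lemma \ref{l:union}(b) shows that we cannot stop after a
successful run. Hence, on $\mathcal E$, some run does not succeed.

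The instance in round $i$ is determined by $G$ and $\pi_1,\dots,\pi_{i-1}$. By
Proposition \ref{p:run} and Lemmas \ref{l:Gamma}, \ref{l:count} and
\ref{l:union},
\[
\Pr[\ch(\Gnp)>k_0]\le\Pr[\mathcal E\text{ fails}]+n\cdot n^{-2}=o(1).
\]
The theorem follows with $C=C_0+1$.
\end{proof}

\section{Concluding remarks and open problems}
We have shown that the choice number and the chromatic number of $\Gnp$ differ
w.h.p. by a bounded amount when $\ln^5n\le np\le n^\gamma$. We made no attempt
to optimize the constants. Several questions remain.
\begin{itemize}
\item We do not prove the equality $\ch(\Gnp)=\chi(\Gnp)$ suggested in
\cite{AKS}, or even a difference of at most one. Our argument needs a large
constant number of spare colors in several places, for instance to color the
vertices left over from the last run.
\item The restriction $np\le n^\gamma$ enters most seriously in Lemma
\ref{l:union}. A hole takes about $\ln k$ bits to specify, while an exceptional
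neighbor costs only a constant multiple of $\ln n$. Is the difference bounded
for all $p\le1/2$?
\item We expect Theorem \ref{t:main} to hold for the random regular graphs
studied in \cite{BK}. The main missing ingredients are analogues of Lemma
\ref{l:count} and of Property \ref{G4}, whose proofs use the independence of
the edges.
\end{itemize}

\end{document}
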